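\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rm}{{\mathbb R}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Classification of the bubble dynamics of regular radial solutions to the 5D energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the dynamics of bounded radial solutions to the 5D focusing energy critical wave equation with $H^3\times H^2$ data of any size. For global solutions the data are also assumed to have compact support. Such a solution develops at most one bubble. If it blows up at time $T$, then either the scale $\lambda(t)$ of the bubble is asymptotic to $\kappa (T-t)/|\log (T-t)|$, where $\kappa = 7\pi/(16\sqrt{15})$, or $\lambda(t)/(T-t)^4$ has a finite limit, which we compute. If it is global and does not scatter, then either $\lambda(t)$ is asymptotic to $\kappa t/\log t$, or $\lambda(t)$ has a finite limit. Both logarithmic laws are realized by smooth, compactly supported data.
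\end{abstract}

\section{Introduction}

\paragraph{Assumptions} The equation studied in this paper is
\[
 \left\{\begin{array}{ll} \partial_t^2 u - \Delta u = F(u) \doteq |u|^{4/3}u, & x\in \Rm^5;\\ (u,u_t)|_{t=0} = (u_0,u_1). & \end{array}\right. \quad (CP1)
\]
Let $[0,T)$ be the forward lifespan of $u$. We call $u$ a \emph{regular bounded solution} if
\begin{itemize}
 \item the data are radial and belong to $H^3\times H^2(\Rm^5)$;
 \item $(u,u_t)$ is bounded in $\dot H^1\times L^2$ on $[0,T)$;
 \item in the case $T=+\infty$, the data have compact support.
\end{itemize}
There is no restriction on the size of the data.

\paragraph{Topic of this work} The theory of non-radiative solutions was built to describe the final state of large solutions. Its best known outcome is the soliton resolution: a bounded radial solution splits into radiation and rescaled ground states, called bubbles. The resolution does not say how many bubbles appear or how their scales behave. We address these two questions for regular bounded solutions.

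\paragraph{Local theory} We refer to Kenig-Merle \cite{km} for well-posedness in $\dot H^1\times L^2$. The norm of $Y=L_t^{7/3}L_x^{14/3}$ is finite on compact subintervals of the lifespan, and
\[
 \|\nabla^2F(u)\|_{L^1L^2}\lesssim \|u\|_Y^{4/3}\|\nabla^2u\|_Y+\|u\|_Y^{1/3}\|\nabla u\|_Y^2 .
\]
Hence the Strichartz estimates propagate $H^3\times H^2$ regularity up to time $T$. By the radial Sobolev inequalities, $u$ is continuous, it is $C^2$ away from the axis $r=|x|=0$, and $|u|+(r^{1/2}+r)|\nabla_{t,x}u|$ is bounded on compact time intervals.

\paragraph{Soliton resolution} The ground state is $W=(1+r^2/15)^{-3/2}$. We write $W_\lambda=\lambda^{-3/2}W(r/\lambda)$. The following theorem is due to Duyckaerts-Kenig-Merle \cite{dkm}; see also Jendrej-Lawrie \cite{jl}.

\begin{theorem}[Soliton resolution]\label{resolution}
Let $u$ be a radial solution to (CP1), bounded in $\dot H^1\times L^2$ on its forward lifespan $[0,T)$. There are a finite-energy free wave $v_L$, an integer $J\geq0$, signs $\iota_j$ and continuous scales $\lambda_J(t)\ll\dots\ll\lambda_1(t)$ such that
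\[
 \lim_{t\to T}\Big\|\Big(u-v_L-\sum_{j=1}^J\iota_jW_{\lambda_j(t)},\ \partial_tu-\partial_tv_L\Big)\Big\|_{\dot H^1\times L^2}=0 .
\]
If $T<+\infty$, then $J\geq1$ and $\lambda_1\ll T-t$. If $T=+\infty$, then $\lambda_1\ll t$.
\end{theorem}

\paragraph{Non-radiative solutions} Li-Shen-Wang \cite{lsw} proved that a radial weakly non-radiative solution in dimension 5 is determined by two characteristic numbers $\alpha,\beta$, attached to the free waves $tr^{-3}$ and $r^{-3}$. See also Collot-Duyckaerts-Kenig-Merle \cite{cdkm}. It is shown in \cite{lsw} that time translation acts on these numbers by $\beta'=\alpha$, $\alpha'=0$. This law is our starting point. The coefficient of $r^{-3}$ in the tail of $W_{\lambda(t)}$ is $\beta(t)=(15\lambda(t))^{3/2}$. A bubble left to itself tends to move with $\lambda''=0$, which is incompatible with $\beta''=0$ unless it is at rest. A moving bubble must therefore emit the outgoing wave
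\begin{equation}\label{dipole}
 r^{-3}\big(\beta(t-r)+r\beta'(t-r)\big),
\end{equation}
whose radiation profile is $\beta''$. The logarithms in our main theorem measure the energy lost in this way.

\paragraph{Goal of this work} Most known results on the scales are constructions. In dimension 3, Krieger-Schlag-Tataru \cite{kst} and Donninger-Krieger \cite{dk} found continua of rates in finite and infinite time. Hillairet-Rapha\"el \cite{hr} constructed smooth blow-up solutions in dimension 4, following the work of Rapha\"el-Rodnianski \cite{rr} on wave maps and Yang-Mills fields. The closest results to ours are two papers of Jendrej. In \cite{j1} he constructed 5D solutions with $\lambda\simeq(T-t)^4$, and others with faster rates. In \cite{j2} he proved $\lambda\lesssim(T-t)^4$ in dimension 5, assuming that there is a single bubble and that the weak limit of the solution \emph{at the blow-up time} lies in $H^3\times H^2$. We ask what can happen when regularity is imposed only on the initial data.

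\begin{theorem}\label{main}
Let $u$ be a regular bounded solution to (CP1), and put $\kappa=\dfrac{7\pi}{16\sqrt{15}}$.
\begin{itemize}
 \item[(a)] We have $J\leq1$. Thus $u$ either scatters or has exactly one bubble $\iota W_{\lambda(t)}$.
 \item[(b)] If $T<+\infty$, then either
 \begin{equation}\label{log1}
  \lambda(t)=(\kappa+o(1))\frac{T-t}{|\log(T-t)|},
 \end{equation}
 or the limit $\Phi=\lim_{t\to T}\iota u(t,T-t)$ exists in $[0,+\infty)$ and
 \begin{equation}\label{quartic}
  \lim_{t\to T}\frac{\lambda(t)}{(T-t)^4}=\Big(\frac{32\,\Phi}{315\pi}\Big)^2 .
 \end{equation}
 \item[(c)] If $T=+\infty$ and $u$ does not scatter, then either
 \begin{equation}\label{log2}
  \lambda(t)=(\kappa+o(1))\frac{t}{\log t},
 \end{equation}
 or $\lambda(t)$ converges to a limit $\lambda_\infty\in[0,+\infty)$.
\end{itemize}
Moreover, each of \eqref{log1} and \eqref{log2} occurs for radial $C_0^\infty$ data arbitrarily close to $(W,0)$ in $\dot H^1\times L^2$.
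\end{theorem}

\begin{remark}
Regular data therefore produce no bubble towers, no rate $(T-t)^\nu$ with $1<\nu<4$, and no rate $t^\nu$ with $0<\nu<1$. The constant in \eqref{quartic} agrees with the examples of \cite{j1}. To our knowledge the regimes \eqref{log1} and \eqref{log2} are new. The theorem does not determine the exact rate in the degenerate cases $\Phi=0$ and $\lambda_\infty=0$.
\end{remark}

\begin{remark}
Scales have been classified for critical heat flows by Kim-Merle \cite{kimmerle} and for the self-dual Chern-Simons-Schr\"odinger equation by Kim \cite{kim}. Shen \cite{shen} excluded radial multi-bubbles for the 3D wave equation. Other recent rigidity results for wave equations are \cite{jyz,jzz}. Without radial symmetry, resolution into fixed profiles fails in dimension 5, by Chen-Holmer-Shen \cite{chs}.
\end{remark}

\begin{remark}
The proof uses no refined approximate solution. We estimate the remainder and its derivative along $\partial_t+\partial_r$ pointwise, and close the estimate with a Liouville theorem for linearized waves without incoming radiation. The selection of times in Proposition \ref{law} is a variant of the doubling argument of \cite{pqs}. That radiation can slow a collapse logarithmically is known for Yang-Mills fields \cite{bos,rr}. The shooting argument in Section 6 is standard; see \cite{hr}.
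\end{remark}

\paragraph{Structure of this work} Section 2 contains the linear theory. In Section 3 we derive an equation for the smallest scale. Section 4 proves part (a) and separates the alternatives in (b) and (c). The logarithmic laws are proved in Section 5, and solutions obeying them are constructed in Section 6.

\paragraph{Notations} All functions are radial and are written $f(t,r)$. We put $\langle f,g\rangle=\int_0^\infty fg\,r^4dr$, and we define the energy $E$ with the same measure. We also put
\begin{align*}
 &\Box=\partial_t^2-\Delta,& &D=\partial_t+\partial_r,& &[f]=|f|+r|Df|,& &\cP f=r^{-1}\partial_r(r^3f),\\
 &\Lambda=\tfrac32+r\partial_r,& &\Lambda_0=\tfrac52+r\partial_r,& &V=F'(W),& &L=-\Delta-V .
\end{align*}
Note that $[f]$ is a pointwise quantity and that $\cP r^{-3}=0$. Implicit constants are absolute unless stated otherwise.

\section{Preliminary Results}

\paragraph{Some identities} We have $L\Lambda W=0$ and $\langle\Lambda_0\Lambda W,\Lambda W\rangle=0$. Direct computation gives
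\[
 \langle\Lambda W,\Lambda W\rangle=\frac{63\pi}{256}15^{5/2},\qquad \langle V,\Lambda W\rangle=-\frac92 15^{3/2},\qquad \beta_0\doteq\lim_{r\to\infty}r^3\Lambda_0\Lambda W=\frac34 15^{3/2}.
\]
Consequently
\begin{equation}\label{constants}
 c_*\doteq-\frac{\langle V,\Lambda W\rangle}{\langle\Lambda W,\Lambda W\rangle}=\frac{128}{105\pi},\qquad \frac{\langle\Lambda W,\Lambda W\rangle}{\beta_0^2}=\kappa .
\end{equation}
Integrating $(\partial_t-\partial_r)D(r^2w)=r^2\Box w-2w$ along an incoming ray, we obtain
\begin{equation}\label{incoming}
 D(r^2w)(t,r)=D(r^2w)(t+r-R,R)+\int_r^R(r'^2\Box w-2w)(t+r-r',r')\,dr' .
\end{equation}

\begin{lemma}\label{free}
A radial free wave $h$ with data in $H^3\times H^2$ satisfies
\[
 [h](t,r)\lesssim\int_0^1\theta\,|h(t-r+2r\theta,0)|\,d\theta,\qquad \cP h(t,r)=\frac32\int_{t-r}^{t+r}h(v,0)\,dv .
\]
In particular $3h(t\pm r,0)=\partial_r\cP h(t,r)\pm\cP h_t(t,r)$.
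\end{lemma}
\begin{proof}
By \cite{lsw}, $h=r^{-3}\int_{t-r}^{t+r}(v-t)G(v)dv$, where $G$ is the radiation profile. Thus $\cP h=G(t+r)-G(t-r)$ and $G'=\frac32h(\cdot,0)$. An integration by parts gives $h=6\int_0^1\theta(1-\theta)h(t-r+2r\theta,0)d\theta$. On $h(t-r+2r\theta,0)$ the operator $rD$ acts as $\theta\partial_\theta$. One more integration by parts proves the inequality.
\end{proof}

\noindent Let $\Box^{-1}f$ be the solution to $\Box w=f$ with zero data at time $t_0$. Sources are extended by zero to $t<t_0$. The value $t_0=-\infty$ is allowed when the integrals below converge.

\begin{lemma}\label{duhamel}
Assume that $[f]$ is locally bounded. Let $w=\Box^{-1}f$, $\tau=t-t'$ and $\Gamma=\{(t',r'):|r-r'|<\tau<r+r'\}$. Then
\begin{align}
 w(t,r)&=\iint_\Gamma K_0f\,dt'dr',\qquad K_0=\frac{r'(r^2+r'^2-\tau^2)}{4r^3};\label{kernel}\\
 2\cP w(t,r)&=\iint_\Gamma\cP f=\iint_\Gamma r'f-\int_0^\infty r'^2\big(f(t-r-r',r')+\mathrm{sgn}(r-r')f(t-|r-r'|,r')\big)dr'.\label{Pformula}
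\end{align}
With $f$ evaluated at $(t',r')=(t-r-x+r\theta,\,x+r\theta)$, we also have
\begin{equation}\label{nullformula}
\begin{aligned}
 w&=\int_0^1\!\!\int_0^\infty\theta\big(r'f+x(1-\theta)D(r'f)\big)\,dxd\theta,\\
 rDw&=\int_0^1\!\!\int_0^\infty\theta\big(r\theta-x(2-3\theta)\big)D(r'f)\,dxd\theta .
\end{aligned}
\end{equation}
Hence $[w](t,r)\lesssim\int_0^1\theta\,\cJ_\theta f\,d\theta$, where $v=t-r+2r\theta$ and
\[
 \cJ_\theta f=\int_{r\theta}^{v-t_0}r'[f](v-r',r')\,dr'+(v-t_0)^2|f(t_0,v-t_0)| .
\]
Here $\cJ_\theta f=0$ if $v-t_0<r\theta$. We call the last summand the boundary term.
\end{lemma}
\begin{proof}
The function $\cP w$ solves the 1D wave equation with source $\cP f=\partial_r(r^2f)+rf$ and vanishes at $r=0$. D'Alembert's formula gives \eqref{Pformula}. Applying $\cP$ to the right side of \eqref{kernel} yields the same expression, which proves \eqref{kernel}. In the variables $(x,\theta)$ this formula reads
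\[
 w=\int_0^1\!\!\int_0^\infty\Big(\theta+\frac xr(2\theta-1)\Big)r'f\,dxd\theta .
\]
Since $\partial_\theta(r'f)=rD(r'f)$, an integration by parts gives the first line of \eqref{nullformula}. The second line follows as in Lemma \ref{free}. The boundary term comes from the jump of $f$ at $t_0$.
\end{proof}

\noindent The second time derivative of a bubble decays only like $r^{-3}$. The next lemma handles sources of this kind.

\begin{lemma}\label{Tlemma}
Extend $K_0$ by zero outside $\Gamma$, and define
\[
 \cT\varphi(t,r)=\int_0^\infty\!\!\int_0^\infty K_2\,\varphi(t-\tau,r')\,d\tau dr',\qquad K_2(\tau)=\int_\tau^\infty(\tau'-\tau)K_0(\tau')\,d\tau' .
\]
Then $\cT(f_{tt})=\Box^{-1}f-(-\Delta)^{-1}f$, so that $\cT\varphi=-\Box^{-1}(-\Delta)^{-1}\varphi$ when $t_0$ is finite. If $|\varphi|\leq Q(t)\lambda(t)^3(\lambda(t)+r)^{-7}$, then
\begin{equation}\label{Tbound}
 [\cT\varphi](t,r)\lesssim\int_0^{t-t_0}\frac{Q\lambda}{(\lambda+r+\tau)^2}\Big(\frac{\lambda}{\lambda+(\tau-r)_+}\Big)^2d\tau,
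\end{equation}
where $Q$ and $\lambda$ are evaluated at $t-\tau$.
\end{lemma}
\begin{proof}
We have $\int\tau K_0\,d\tau=0$, and $\int K_0\,d\tau=r'^4/(3\max\{r,r'\}^3)$ is the kernel of $(-\Delta)^{-1}$. Two integrations by parts in $\tau$ give the identity.

For $\tau\leq|r-r'|$ we have $K_2=-\tau r'^4/(3\max\{r,r'\}^3)$, and for $\tau\geq r+r'$ we have $K_2=0$. The remaining interval has length $2\min\{r,r'\}$. On it $|K_0|+r|(\partial_\tau+\partial_r)K_0|\lesssim r'^2/r^2$, and $\partial_\tau+\partial_r$ annihilates $r+r'-\tau$. Therefore
\[
 |K_2|+r|(\partial_\tau+\partial_r)K_2|\lesssim\frac{r'^4}{(r+r')^2}\mathbf 1_{\tau<r+r'}\lesssim\frac{(\lambda+r')^4}{(\lambda+r+\tau)^2}\mathbf 1_{r'>\tau-r}.
\]
Integration in $r'$ gives \eqref{Tbound}.
\end{proof}

\noindent From now on we fix $Z\in C_0^\infty((0,\infty))$ with $\langle W,Z\rangle=0$ and $\langle\Lambda W,Z\rangle=1$.

\begin{proposition}[Liouville theorem]\label{liouville}
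Let $t_0=-\infty$, and let $\Phi,B$ be constants. Suppose that $A(t)$ and $[g](t,r)$ are bounded for $t\in\Rm$, $r>0$, that $\langle g(t),Z\rangle=0$, and that
\begin{equation}\label{limit}
 g=\Phi+\Box^{-1}(Vg)+\cT\big(\Delta(A\Lambda W-B\Lambda_0\Lambda W)\big).
\end{equation}
Then $g$ is independent of $t$ and $A=c_*\Phi$. If $\Phi=B=0$, then $g=0$.
\end{proposition}
\begin{proof}
Take $\psi(t)$ with $\hat\psi\in C_0^\infty(\Rm\setminus\{0\})$. Let $X$ be the space of bounded functions of $t$ with spectrum in $\mathrm{supp}\,\hat\psi$. Fourier multipliers of class $C^1$ near this compact set act on $X$, with norm controlled by their $C^1$ norm. Write $\psi*A=a''$ with $a\in X$, and put $h=\psi*g-a\Lambda W$. Since $-\Delta\Lambda W=V\Lambda W$, Lemma \ref{Tlemma} gives $h=\Box^{-1}(Vh)$.

Let $\phi(\xi,r)$ be the regular solution to $L\phi=\xi^2\phi$ with $\phi(\xi,0)=1$. The function $w=r^2\phi$ is real and solves $w''+\xi^2w=(2r^{-2}-V)w$. The coefficient on the right is integrable at infinity. Hence, locally uniformly in $\xi\neq0$, we have $w=O(1)$ and $\partial_\xi w=O(r)$, and $w'^2+\xi^2w^2$ has a positive limit as $r\to\infty$.

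The map $r\mapsto h(\cdot,r)\in X$ is a bounded solution to the ordinary differential equation $Lh=-\partial_t^2h$. By uniqueness, $h(\cdot,r)$ is obtained from $h(\cdot,0)$ by the multiplier $\phi(\xi,r)$. On the axis, \eqref{nullformula} gives $3h(t,0)=\int_0^\infty(rVh+r^2Vh_t)(t-r,r)dr$. Thus $h(\cdot,0)$ is annihilated by the multiplier
\[
 d(\xi)=1-\int_0^\infty V\phi\chi\,r^4dr,\qquad \chi=\frac{(1+i\xi r)e^{-i\xi r}}{3r^3},
\]
where the integral converges in $C^1$. Since $-\Delta\chi=\xi^2\chi$ for $r>0$, we have
\[
 d(\xi)=\lim_{r\to\infty}r^4(\chi\phi_r-\chi_r\phi)=\frac{i\xi}3\lim_{r\to\infty}e^{-i\xi r}(w'+i\xi w)\neq0 .
\]
So $h=0$. The orthogonality condition then gives $a=0$ and $\psi*g=0$.

It follows that the bounded functions $A$ and $g(\cdot,r)$ have spectrum in $\{0\}$, so they are constant in time. By \eqref{limit} and \eqref{Tbound}, $[g-\Phi]=O(1/r)$ and
\[
 L(g-\Phi)=\Phi V+A\Lambda W-B\Lambda_0\Lambda W .
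\]
Pairing with $\Lambda W$ gives $A=c_*\Phi$. If $\Phi=B=0$, then $g$ is a bounded solution to $Lg=0$. It is thus a multiple of $\Lambda W$, and it vanishes by orthogonality.
\end{proof}

\section{The Equation of the Scale}

\paragraph{Configurations} Let $u$ be a radial $H^3\times H^2$ solution on $[t_0,T)$. Let $\lambda(t)>0$ be a $C^2$ function with $\langle u(t),Z(\cdot/\lambda(t))\rangle=0$. We put
\[
 g=u-W_{\lambda},\qquad b=\lambda',\qquad A=\lambda^{-1/2}\lambda'',\qquad B=\lambda^{-3/2}b^2,
\]
so that $\partial_t^2W_\lambda=\lambda^{-2}(B\Lambda_0\Lambda W-A\Lambda W)(r/\lambda)$. Let $h$ be the free wave with data $(g,g_t)$ at time $t_0$. We treat two cases together.
\begin{itemize}
 \item \emph{Unweighted case:} $\rho(t)=T-t$, possibly infinite, and $\omega=k=1$.
 \item \emph{Weighted case:} $t_0>0$ and $u=0$ for $r\geq t$. Here $\rho(t)=t$, $\omega=t^{13/6}$ and $k=\big(\frac{t}{t-r+t_0}\big)^{1/6}$.
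\end{itemize}
Let $\cK=\{t_0\leq t<T,\ r\leq\rho(t)\}$. For a function $X(t)\geq0$ we write $X^*(t)=\omega(t)^{-1}\sup_{[t_0,t]}\omega X$.

Fix a large absolute constant $C_0$. Suppose we are given a locally Lipschitz function $H(t)>0$ and a function $\mu(t)>0$, where $\mu\equiv+\infty$ is allowed. We speak of an \emph{$\eps$-configuration} if
\begin{itemize}
 \item[(H1)] $|\lambda'|+|\lambda\lambda''|\leq\eps$ and $\lambda\leq\eps\min\{\rho,T-t,\mu\}$;
 \item[(H2)] $[g]\leq\eps r^{-3/2}+C_0(\mu+r)^{-3/2}\mathbf 1_{r\leq\rho/2}$ in $\cK$;
 \item[(H3)] $[h]\leq Hk$ in $\cK$, $\mu^{-3/2}\leq H$ and $0\leq\lambda(\log\omega H)'\leq\eps$. In the weighted case, also $\lambda^{2/3}\leq\omega H$ at time $t_0$.
\end{itemize}

\begin{lemma}\label{reduction}
Let $u$ be a regular bounded solution with $J\geq1$ and, without loss of generality, $\iota_J=1$. Use the unweighted case if $T<+\infty$. Use the weighted case, after a time translation, if $T=+\infty$. The scales can be chosen $C^2$, with $\langle u,Z(\cdot/\lambda_j)\rangle=0$ and
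\begin{equation}\label{pointwise}
 |\lambda_j'|+|\lambda_j\lambda_j''|\to0,\qquad \sup_{r\leq\rho(t)}r^{3/2}\Big[u-\sum_j\iota_jW_{\lambda_j}\Big]\to0\qquad(t\to T).
\end{equation}
Given $\eps>0$, every $t_0$ close enough to $T$ yields an $\eps$-configuration with
\[
 \lambda=\lambda_J,\qquad \mu=\lambda_{J-1}\quad(\mu\equiv+\infty\hbox{ if }J=1),\qquad H=\max\{C(t_0)/\omega,\ (\mu^{-3/2})^*\}.
\]
\end{lemma}
\begin{proof}
At the scale $\lambda_j(t)$, the pair $(u,u_t)$ converges to $(\iota_jW,0)$ in $H^1_{loc}\times L^2_{loc}$ away from the origin. By the implicit function theorem we achieve the orthogonality after multiplying $\lambda_j$ by $1+o(1)$. Differentiating it once gives $\lambda_j'\to0$. Differentiating it twice and using $\Delta W+F(W)=0$ gives $\lambda_j\lambda_j''\to0$.

Let $S=\sum\iota_jW_{\lambda_j}$. Theorem \ref{resolution} and the radial Sobolev inequality give $r^{3/2}|u-S|\to0$ uniformly in $r\leq\rho$, and uniformly in all $r$ if $T=+\infty$. Also $|\partial_tS|=o(r^{-5/2})$. Fix a late time $t_1$. On the incoming ray through $(t,r)$, at times $t'\in[t_1,t]$, we thus have
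\[
 r'^{3/2}|u(t',r')-S(t,r')|+r'^{7/2}|F(u(t',r'))+\Delta S(t,r')|\leq\eta(t_1),
\]
where $\eta(t_1)\to0$ as $t_1\to T$. Apply \eqref{incoming} with $R=t+r-t_1$ to $w=u-S(t,\cdot)$, the time in $S$ being frozen. The integral is $O(\eta(t_1)r^{-1/2})$. The term at time $t_1$ is $o(r^{-1/2})$ as $t\to T$. Indeed it is bounded if $T<+\infty$, and it is $O(\lambda_1(t)^{3/2}R^{-2})$ if $T=+\infty$. This proves \eqref{pointwise}, and (H1), (H2) follow.

If $T<+\infty$, then $[h]$ is bounded in $\cK$. If $T=+\infty$, the data of $h$ equal $-(W_\lambda,\partial_tW_\lambda)$ for large $r$. Lemma \ref{free} then gives $h(v,0)=O(v^{-4})$, and hence $[h]\leq C(t_0)k/\omega$. The rest of (H3) is clear.
\end{proof}

\paragraph{Decomposition of the remainder} In the rest of this section we consider any $\eps$-configuration with $\eps$ small. Since $\Box g=F(u)-F(W_\lambda)-\partial_t^2W_\lambda$, we have
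\begin{equation}\label{decomposition}
 g=e+\Box^{-1}f+\cT\varphi,\qquad e=h+\Box^{-1}F(g),
\end{equation}
where $f=F(u)-F(W_\lambda)-F(g)$ and $\varphi=\partial_t^2F(W_\lambda)$. The function $e$ is the external field acting on the bubble.

Put $\nu(y)=\min\{y,1/y\}^{1/6}$. We have $f=g\int_0^1(F'(W_\lambda+xg)-F'(xg))dx$, and $F''$ is H\"older continuous of order $1/3$. Moreover $r^{3/2}[W_\lambda]\lesssim\nu(r/\lambda)^3$ and $r^{3/2}[g]\lesssim1$. Therefore
\begin{equation}\label{sources}
 [f]\lesssim r^{-2}\nu(r/\lambda)[g],\qquad [F(g)]\lesssim[g]^{7/3},\qquad |\varphi|\lesssim(|A|+B)\lambda^3(\lambda+r)^{-7}.
\end{equation}
The quantity to be estimated is
\[
 m=(N+|A|+B+H)^*,\qquad N(t)=\sup_{r\leq\rho(t)}[g]/k .
\]
It is finite for each $t<T$. We shall use the time $s=\int dt/\lambda$, which tends to $+\infty$ as $t\to T$ by (H1). The function $q=\lambda^{-3/4}b=4(\lambda^{1/4})'$ satisfies
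\begin{equation}\label{riccati}
 q^2=B,\qquad q'=\lambda^{-1/4}\big(A-\tfrac34q^2\big),\qquad |dq/ds|\lesssim\eps^{1/2}(|A|+B)^{1/2}.
\end{equation}

\begin{lemma}\label{outside}
In the weighted case, $[g]\lesssim\min\{m(t)(t/r)^2,\ \eps r^{-3/2}\}$ for $r\geq t$.
\end{lemma}
\begin{proof}
Here $[g]=[W_\lambda]\lesssim\lambda^{3/2}r^{-3}+B^{1/2}\lambda^{5/4}r^{-2}$, and (H1) gives the second bound. Since $\lambda\leq t$, the first bound follows once we know $\lambda(t)\lesssim M^{3/2}$, where $M=\omega(t)m(t)$. By (H3) there is a last time $t_*\leq t$ at which $\lambda\leq M^{3/2}$. If $t_*<t$, then $t_*\geq\lambda(t_*)=M^{3/2}$. Integrating $|q(t')|\leq M^{1/2}t'^{-13/12}$ gives $\lambda(t)^{1/4}\lesssim M^{3/8}+M^{1/2}t_*^{-1/12}\lesssim M^{3/8}$.
\end{proof}

\noindent Along a backward ray the bubble may pass through many scales. The next lemma shows that this causes no logarithmic loss.

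\begin{lemma}\label{tail}
Let $I=[x_0,x_1]\subset[0,\infty)$ and $\lambda_*=\lambda(t_*)$. For $x\in I$ evaluate $\lambda$ and $B$ at the time $t_*-(x-x_0)\geq t_0$. Assume that $B\lesssim M$ and $0\leq Q\lesssim M$ on $I$, and that $Q\lesssim\lambda^{-3/2}$ wherever $x\geq\lambda$. Then for $K\geq2$,
\[
 \int_{I\setminus[\lambda_*/K,K\lambda_*]}\nu(x/\lambda)Q(x)\frac{dx}x\lesssim(K^{-1/6}+\eps^{1/7})M .
\]
\end{lemma}
\begin{proof}
We have $|\lambda-\lambda_*|\leq\eps x$. Where $\lambda\leq16\lambda_*$, it follows that $\nu(x/\lambda)\lesssim\nu(x/\lambda_*)$. This set contributes $O(K^{-1/6}M)$. Where $\lambda>16\lambda_*$, we have $\lambda\leq2\eps x$ and $\lambda^{1/4}\leq2(\lambda^{1/4}-\lambda_*^{1/4})\lesssim M^{1/2}x$. There we also have $Q\lesssim M^{8/9}\lambda^{-1/6}$. With $y=M^{2/3}x$ these bounds give $\nu Q\lesssim M\min\{\eps^{1/6},y^{1/2},y^{-1/6}\}$. It remains to integrate against $dy/y$.
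\end{proof}

\noindent Let $K\geq2$ with $K\eps$ small. The \emph{core} of $\cJ_\theta f$ is the part of the integral where $\lambda_*/K\leq r'\leq K\lambda_*$, with $\lambda_*=\lambda(v-r\theta)$. The core of \eqref{Tbound} is the part where $\tau\leq K\lambda(t)$.

\begin{lemma}\label{estimates}
The following estimates hold in $\cK$.
\begin{itemize}
 \item[(a)] $[\Box^{-1}F(g)]\lesssim(\eps^{4/3}m+H)k$. The term $H$ can be omitted if $\mu\equiv+\infty$.
 \item[(b)] The boundary term of $\cJ_\theta f$ is $\lesssim\nu\big(\frac{v-t_0}{\lambda(t_0)}\big)H(t)\frac{\omega(t)}{\omega(v)}$. Apart from this term and the cores, the contributions to $[\Box^{-1}f]+[\cT\varphi]$ are $\lesssim(K^{-1/6}+\eps^{1/7})mk$.
 \item[(c)] For an absolute constant $K_1$ we have
 \[
  m\lesssim H+n^*,\qquad n\doteq|A|+B+\sup_{\lambda/K_1\leq r\leq K_1\lambda}[g].
 \]
\end{itemize}
\end{lemma}
\begin{proof}
Fix $(t,r)\in\cK$. For $X\in\{m,H,n^*\}$ write $X_v=X(t)\omega(t)/\omega(v)$. Then
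\begin{equation}\label{average}
 \int_0^1\theta X_v\mathbf 1_{v\geq t_0}\,d\theta\lesssim X(t)k(t,r).
\end{equation}
This is clear except in the weighted case with $r\geq t/2$, where it follows from $\theta\leq v/r$. It therefore suffices to bound each $\cJ_\theta$ in terms of the $X_v$.

The \emph{inner part} of the ray $t'+r'=v$ will mean the whole ray in the unweighted case, and the part $r'\leq v/3$ in the weighted case. On it $[g]+B\lesssim m_v$. By (H2) and (H3),
\[
 [g]\lesssim\min\{m_v,\eps r'^{-3/2}\}+\min\{H_v,r'^{-3/2}\},
\]
and the second term is absent if $\mu\equiv+\infty$. Hence $\int r'[g]^{7/3}dr'\lesssim\eps^{4/3}m_v+H_v$ on the inner part. For $f$ we use \eqref{sources} and Lemma \ref{tail} with $Q=[g]$.

On the rest of the ray we have $\nu(r'/\lambda)\lesssim\eps^{1/6}$ and $r'^{3/2}[g]\lesssim\eps$. By Lemma \ref{outside},
\[
 [g]\lesssim m_v\Big(\frac v{v-2r'}\Big)^{1/6}\quad(r'<v/2),\qquad [g]\lesssim m_v\Big(\frac v{v-r'}\Big)^{1/6}\quad(r'>v/2).
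\]
This part contributes $O(\eps^{1/6}m_v)$ for $f$ and $O(\eps^{4/3}m_v)$ for $F(g)$.

For the boundary terms we use $|g(t_0,v-t_0)|\lesssim H_v$. This follows from (H3) and, outside $\cK$, from the $r^{-3}$ decay of $g=-W_\lambda$.

The kernel in \eqref{Tbound} is at most $\nu(\tau/\lambda)/\tau$. So Lemma \ref{tail} applies with $Q=|A|+B$, except for $t'=t-\tau\leq t/2$ in the weighted case. In that range $Q\leq m(t)(t/t')^{13/6}$, and the kernel is $\lesssim\eps t't^{-2}\min\{1,t'^2/(t-r)^2\}$. The integral is $O(\eps mk)$. This proves (a) and (b).

If $K_1=2K$, the cores contribute $O(n^*k)$. Thus $m\lesssim H+n^*+(K^{-1/6}+\eps^{1/7})m$, and (c) follows for a large absolute $K$.
\end{proof}

\begin{lemma}\label{compactness}
Consider $\eps_i$-configurations with $\eps_i\to0$, times $t_i$, and numbers $m_i>0$, $\Phi_i$. Use the coordinates $\bar t=(t-t_i)/\lambda(t_i)$ and $y=r/\lambda(t_i)$. Assume that on every bounded set of $(\bar t,y)$, for $i$ large, $m\leq Cm_i$ with $C$ fixed, and $[e-\Phi_i]=o(m_i)$. Assume also that one of the following holds:
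\[
 \hbox{(i)}\quad (t_i-t_0)/\lambda(t_i)\to+\infty;\qquad\qquad \hbox{(ii)}\quad \Phi_i=0\ \hbox{ and }\ (H+B)(t_i)=o(m_i).
\]
Then $A(t_i)=c_*\Phi_i+o(m_i)$, and $g(t,r)-g(t_i,r)=o(m_i)$ locally uniformly in $\bar t\in\Rm$, $y>0$. In case (ii) we also have $n(t_i)=o(m_i)$.
\end{lemma}
\begin{proof}
We may argue along subsequences. Extend $g,A,B,e$ by zero to $t<t_0$, and regard $g/m_i$ and $A/m_i$ as functions of $(\bar t,y)$. They converge weak-$*$ to limits $\bar g$ and $\bar A$, and $rDg/m_i$ converges to $yD\bar g$. The functions $[\bar g]$ and $\bar A$ are bounded. By \eqref{riccati}, $B/m_i$ converges to a constant $\bar B$. By Lemma \ref{estimates}(a) we may assume $\Phi_i/m_i\to\bar\Phi$.

We pass to the limit in \eqref{decomposition}. Under either (i) or (ii) the boundary terms are $o(m_i)$. The other contributions outside the cores are $O(K^{-1/6}m_i)+o(m_i)$. On compact subsets of $\{y>0\}$ we have $r^{3/2}[g]\to0$, and so $[\lambda^2f-V(r/\lambda)g]=o(m_i)$. Up to $o(m_i)$, the cores are therefore integrals of $g$, $Dg$, $A$ and $B$ against the kernels of \eqref{nullformula} and Lemma \ref{Tlemma}. These kernels depend continuously, in $L^1$, on the point $(\bar t,y)$ with $y>0$. Letting $i\to\infty$ and then $K\to\infty$, we find that $g/m_i$ and $rDg/m_i$ converge locally uniformly in $\{y>0\}$, and that the limits satisfy \eqref{limit}.

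Next we differentiate $\langle g,Z(\cdot/\lambda)\rangle=0$ twice. We use the equation for $g_{tt}$, write $g_t=Dg-g_r$, and integrate by parts. This gives
\[
 A=B\langle\Lambda_0\Lambda W,Z\rangle+\langle g(t,\lambda\,\cdot),LZ\rangle+O(\eps N).
\]
Thus $A/m_i$ also converges locally uniformly. All the conclusions now follow from Proposition \ref{liouville}.
\end{proof}

\begin{proposition}\label{law}
\begin{itemize}
 \item[(a)] If $\eps$ is small enough, then $m\lesssim B^*+H$.
 \item[(b)] Given $\eta>0$, there is $K$ with the following property. Assume $\eps\leq K^{-2}$ and $t\geq t_0+K\lambda(t)$. Assume that for some constant $\Phi$ we have $[e-\Phi](t',r)\leq m(t)/K$ whenever $|t'-t|,r\leq K\lambda(t)$. Then
 \[
  |A(t)-c_*\Phi|\leq\eta m(t),
 \]
 and $|g(t',r)-g(t,r)|\leq\eta m(t)$ for $|t'-t|\leq\lambda(t)/\eta$ and $\eta\leq r/\lambda(t)\leq1/\eta$.
\end{itemize}
\end{proposition}
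\begin{proof}
Suppose (a) fails along a sequence with $\eps=\eps_i\to0$. By Lemma \ref{estimates}(c) there are times $t_i'$ at which $n=n^*$ and $B+H=o(n)$. Since $n\lesssim\lambda^{-3/2}$, the function $\omega n$ grows at most like $\exp(C\eps s)$. Hence $\omega n\exp(-\eps^{1/4}s)$ attains its maximum over $[t_i',T)$ at some time $t_i$. Put $m_i=n(t_i)$. Then $n^*(t_i)=m_i$, and
\[
 \omega(t)n(t)\leq\omega(t_i)m_i\exp\big(\eps^{1/4}(s(t)-s(t_i))\big),\qquad t\geq t_i'.
\]
This inequality at $t=t_i'$, together with (H3), gives $H(t_i)=o(m_i)$. By \eqref{riccati}, the variation of $\omega^{1/2}q$ over $[t_i',t_i]$ is $\lesssim\eps^{1/4}(\omega(t_i)m_i)^{1/2}$. So $B(t_i)=o(m_i)$ as well. By Lemma \ref{estimates}, we have $m\lesssim m_i$ and $[e]=o(m_i)$ on bounded sets of $(\bar t,y)$. Case (ii) of Lemma \ref{compactness} gives $n(t_i)=o(m_i)$, a contradiction.

By (a), (H3) and \eqref{riccati}, the derivative of $\log(B^*+H)$ with respect to $s$ is $O(\eps^{1/2})$. Thus
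\begin{equation}\label{slow}
 m(t')\simeq m(t)\qquad\hbox{for }|t'-t|\leq\eps^{-1/2}\lambda(t).
\end{equation}
If (b) failed along a sequence $K\to\infty$, we would contradict case (i) of Lemma \ref{compactness} with $m_i=m(t_i)$.
\end{proof}

\section{The Number of Bubbles}

Where $b\neq0$ we put $\ell=\lambda/b$. Then
\begin{equation}\label{ell}
 \ell'=1-\frac AB,\qquad (\log B)'=\Big(\frac{2A}B-\frac32\Big)\frac1\ell,\qquad (\log|b|)'=\frac A{B\ell}.
\end{equation}
We first show that the regime $|A|\ll B$ sustains itself.

\begin{lemma}\label{persistence}
Assume $b(t_1)\neq0$. Assume that $|A(t)|\leq B(t)/100$ at every time $t\geq t_1$ for which
\begin{equation}\label{half}
 (B/H)(t)\geq\tfrac12\max_{[t_1,t]}B/H .
\end{equation}
\begin{itemize}
 \item[(a)] Suppose $\ell(t_1)<0$, and $(\log H)'\leq1/|\ell(t_1)|$ for $t_1\leq t\leq t_1+2|\ell(t_1)|$. Then \eqref{half} holds on $[t_1,T)$, and $T\leq t_1+2|\ell(t_1)|$.
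 \item[(b)] Suppose $H=Ct^{-13/6}$ and $\ell(t_1)\geq2t_1/3$. Then \eqref{half} holds on $[t_1,T)$, and there $b>0$ and $B/H\geq ct^{3/5}$ for some $c>0$.
\end{itemize}
\end{lemma}
\begin{proof}
We use a continuity argument. As long as \eqref{half} holds, $b$ does not vanish and $\ell'\geq0.99$. In case (a), $|\ell|$ decreases, so $B/H$ increases by \eqref{ell}. Hence \eqref{half} persists. The bound on $T$ follows because $\ell$ cannot vanish before time $T$.

In case (b), $\ell\geq\ell_0\doteq\frac23t_1+0.99(t-t_1)$, and $\frac23t\leq\ell_0\leq t$. For $t_1\leq t'\leq t$, \eqref{ell} gives
\[
 \frac{(B/H)(t)}{(B/H)(t')}\geq\Big(\frac t{t'}\Big)^{13/6}\Big(\frac{\ell_0(t')}{\ell_0(t)}\Big)^{1.54}\geq\Big(\frac23\Big)^{1.54}\Big(\frac t{t'}\Big)^{3/5}.
\]
Since $(2/3)^{1.54}>1/2$, the argument closes.
\end{proof}

\paragraph{Fast times} In the rest of this section and in Section 5, $u$ is a regular bounded solution with $J\geq1$, and we use the configurations of Lemma \ref{reduction}. We have $[e]\lesssim(H+\eps^{4/3}m)k$. Proposition \ref{law} with $\Phi=0$ and \eqref{slow} therefore provide an absolute constant $C_1\geq1$ such that, for $\eps$ small,
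\[
 t\geq t_0+C_1\lambda(t),\quad 2B(t)\geq\max\{B^*(t),C_1H(t)\}\qquad\Longrightarrow\qquad|A(t)|\leq B(t)/100 .
\]
Call $t_1\geq t_0+C_1\lambda(t_1)$ a \emph{fast time} if $B(t_1)=B^*(t_1)\geq C_1H(t_1)$. Since $\omega H$ is non-decreasing, the standing hypothesis of Lemma \ref{persistence} holds at a fast time. At such a time $(\omega B)'\geq0$, so \eqref{ell} shows that
\begin{equation}\label{fast}
 \hbox{either }\ \ell(t_1)<0,\qquad\hbox{or }\ T=+\infty\ \hbox{ and }\ \ell(t_1)\geq2t_1/3 .
\end{equation}

\begin{proposition}
We have $J=1$.
\end{proposition}
\begin{proof}
Assume $J\geq2$, and put $\iota=\iota_{J-1}$. At a fast time we would have $|\ell|=\lambda^{1/4}B^{-1/2}\leq\eps^{1/4}\mu\ll\rho$. Then $\ell<0$ by \eqref{fast}. Since $(\log H)'\leq\frac32|\mu'|/\mu$, Lemma \ref{persistence}(a) would give $T-t_1\leq2\eps^{1/4}\mu(t_1)$, which is false. So there is no fast time. As $\omega\mu^{-3/2}\to+\infty$, it follows that $B^*\leq C_1H$ near $T$. Hence $m\lesssim H$ near $T$, with an absolute constant.

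Choose $t_i\to T$ with $H(t_i)=\mu_i^{-3/2}$, where $\mu_i=\mu(t_i)$. Rescale space and time by $\mu_i$ around $(t_i,0)$. By \eqref{pointwise}, $\mu_i^{3/2}g$ converges to $\iota W$ together with its $D$ derivative, locally uniformly away from the axis. On the rays issuing from a bounded set of the rescaled variables we have $[g]\lesssim\min\{\mu_i^{-3/2},r'^{-3/2}\}$. The free wave $h$ and the boundary terms are $o(\mu_i^{-3/2})$. We apply dominated convergence in \eqref{nullformula} and use that $\Box^{-1}F(W)=W$ when $t_0=-\infty$. This gives
\[
 [e-\iota W_{\mu_i}]=o(\mu_i^{-3/2})\qquad\hbox{uniformly for }|t-t_i|,\,r\leq2\mu_i .
\]
Recall that $\lambda/\mu\to0$. If $\eps$ was fixed small enough, Proposition \ref{law}(b) with $\Phi=\iota\mu_i^{-3/2}$ gives $\iota\mu_i^{3/2}A\geq c_*/2$ on $[t_i,t_i+\mu_i]$ for large $i$.

Consider $p=(\lambda/\mu_i)^{1/4}$ as a function of $(t-t_i)/\mu_i\in[0,1]$. It tends to zero uniformly, and
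\[
 4pp''=\mu_i^{3/2}A-12p'^2 .
\]
Let $c=(c_*/48)^{1/2}$. Wherever $|p'|\leq c$, we have $\iota p''\geq c_*/(16p)\to+\infty$. By the mean value theorem, $p'=o(1)$ at some point of $[0,1/3]$. From there $\iota p'$ reaches $c$ in time $o(1)$, and afterwards it stays at least $c$. This contradicts $p\to0$.
\end{proof}

\noindent Part (a) of Theorem \ref{main} is proved. From now on $\mu\equiv+\infty$ and $\omega H$ is constant. The two alternatives in (b) and (c) are distinguished by whether $\omega B$ is bounded.

\begin{proposition}\label{bounded}
Assume that $\omega B$ is bounded. If $T=+\infty$, then $\lambda$ has a finite limit. If $T<+\infty$, then $u(t,T-t)$ has a finite limit $\Phi\geq0$ and \eqref{quartic} holds.
\end{proposition}
\begin{proof}
If $T=+\infty$, then $(\lambda^{1/4})'=O(t^{-13/12})$ is integrable.

Let $T<+\infty$. Then $\lambda=O((T-t)^4)$. By Proposition \ref{law}(a), $N+|A|+B\leq M$ near $T$ for some constant $M$. We now let $t_0\to T$, so that $\eps\to0$. In the present case, the proof of Lemma \ref{estimates} uses $H$ only to bound $g(t_0)$. It therefore gives $[g-h]\lesssim M$. So we may take $H\simeq m\simeq M$ uniformly in $t_0$.

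As $(t,r)\to(T,0)$ we have $[h-h(T,0)]\to0$, and $[e-h]\lesssim\eps^{4/3}M$. Thus Proposition \ref{law}(b) applies with $\Phi=h(T,0)$. On the cone $r=T-t$ we have $W_\lambda\to0$. The cores also tend to zero there, because $\lambda/r\to0$, and the boundary terms are $O(\eps^{1/6}M)$. Lemma \ref{estimates}(b) with $K=\eps^{-1/2}$ then shows that
\[
 \limsup_{t\to T}\big(|A(t)-c_*h(T,0)|+|u(t,T-t)-h(T,0)|\big)\to0\qquad\hbox{as }t_0\to T .
\]
Hence $u(t,T-t)$ has a finite limit $\Phi$, and $A\to c_*\Phi$.

By \eqref{riccati}, near $T$ the bounded function $q$ can cross a level with $\frac34q^2\neq c_*\Phi$ in one direction only. So $q$ converges. Since $\int^T\lambda^{-1/4}dt=+\infty$, its limit satisfies $\frac34q^2=c_*\Phi$. Therefore $\Phi\geq0$ and $\lambda/(T-t)^4\to(c_*\Phi/12)^2$, which is \eqref{quartic}.
\end{proof}

\begin{proposition}\label{inertial}
Assume that $\omega B$ is unbounded, and put $\delta=|b|$. As $t\to T$,
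\[
 m\lesssim B,\qquad A=o(B),\qquad \lambda=(1+o(1))\delta\rho,\qquad (\log\delta)'=o(1/\rho).
\]
Moreover $g(t',r)-g(t,r)=o(B(t))$, locally uniformly in $(t'-t)/\lambda(t)\in\Rm$ and $r/\lambda(t)>0$.
\end{proposition}
\begin{proof}
There is a fast time $t_1$. By \eqref{fast} and Lemma \ref{persistence}, we have $B\geq B^*/2$ on $[t_1,T)$, and $\omega B\to+\infty$. Hence, for every later choice of $t_0$, we have $H=o(B)$ and $m\lesssim B$ near $T$. Proposition \ref{law}(b) with $\Phi=0$ and $t_0\to T$ gives $A=o(B)$ and the last assertion. By \eqref{ell}, $\ell'\to1$. If $T<+\infty$, then $\ell\to0$, since otherwise $\log\lambda$ would be bounded. In both cases $|\ell|=(1+o(1))\rho$, and the remaining claims follow from \eqref{ell}.
\end{proof}

\section{The Logarithmic Law}

In this section we assume that $\omega B$ is unbounded and prove \eqref{log1} and \eqref{log2}. Fix $t_0$ so that $b\neq0$ on $[t_0,T)$. Constants may now depend on $u$ and $t_0$. By Proposition \ref{inertial}, $\delta$ varies more slowly than any power of $\rho$, and
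\[
 z\doteq B\lambda=(1+o(1))\delta^{3/2}\rho^{-1/2},\qquad |g|\lesssim Bk\lesssim\delta^{1/2}\rho^{-3/2}k\quad\hbox{in }\cK .
\]
We first identify the wave emitted by the bubble.

\begin{lemma}\label{emitted}
Let $\sigma=\max\{t-r,t_0\}$. In $\cK$ we have $|\cP g(t,r)|\lesssim z(\sigma)$ and $|g(t,r)|\lesssim z(t)/r$. Moreover
\[
 \cP g(t,r)=-(\beta_0+o(1))z(\sigma)\qquad\hbox{as }\sigma\to T\hbox{ and }r/\lambda(\sigma)\to+\infty .
\]
\end{lemma}
\begin{proof}
By \eqref{Pformula},
\[
 \cP g=\cP h+\cP\Box^{-1}f_1-\frac12\iint_\Gamma\cP\partial_t^2W_\lambda,\qquad f_1=F(u)-F(W_\lambda).
\]
Lemma \ref{free} gives $\cP h=O(\rho)$ if $T<+\infty$, and $\cP h=O(\sigma^{-3})$ if $T=+\infty$. Both are $o(z(\sigma))$. Since $\cP r^{-3}=0$, we have
\begin{equation}\label{three}
 |f_1|+r^{-1}|\cP\partial_t^2W_\lambda|\lesssim\frac{\lambda^2|g|}{(\lambda+r)^4}+\frac{B\lambda^3}{(\lambda+r)^5}+|g|^{7/3}.
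\end{equation}
All source points in \eqref{Pformula} satisfy $r'\geq|t'-\sigma|$. We split them into a near zone $r'\leq\rho(\sigma)/4$ and a far zone.

In the near zone $k\lesssim1$, and $\rho,\delta,\lambda$ are comparable to their values at $\sigma$. The first two terms of \eqref{three} contribute at most
\begin{equation}\label{near}
 Cz(\sigma)\int\frac{\lambda(\sigma)\,dr'}{(\lambda(\sigma)+r')^2}\lesssim z(\sigma).
\end{equation}
The third term contributes $O(\delta^{7/6}\rho^{-1/2})$, evaluated at $\sigma$.

In the far zone consider a dyadic piece $r'\simeq R$. Let $\delta_R$ be the value of $\delta$ at a time when $\rho\simeq R$. Inside $\cK$ we have $\rho(t')\simeq R$. Outside $\cK$, which matters only if $T=+\infty$, we have $g=-W_\lambda$ and $\lambda(t')\lesssim\delta_RR$, and we set $k=1$. The three terms of \eqref{three} are then $\lesssim\delta_R^aR^{-7/2}k^{7/3}$, with $a=5/2$, $7/2$ and $7/6$ respectively. The mean of $k^{7/3}$ over a dyadic piece of an incoming ray is bounded. On the outgoing ray in \eqref{Pformula} we have $k^{7/3}\lesssim(R/\rho(\sigma))^{7/18}$. The contribution of the piece is thus $\lesssim\delta_R^aR^{-1/2}(R/\rho(\sigma))^{7/18}$. Since $7/18<1/2$, the sum over $R$ is $\lesssim\delta(\sigma)^a\rho(\sigma)^{-1/2}$.

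So far we have $|\cP g|\lesssim\delta(\sigma)^{7/6}\rho(\sigma)^{-1/2}$. From $r^3g=\int_0^rr'\cP g\,dr'$ we deduce $r|g|\lesssim\delta(t)^{7/6}\rho(t)^{-1/2}$. We insert this improved bound into the third term of \eqref{three}. Its contribution from both zones becomes $O(\delta^{49/18}\rho^{-1/2})=o(z)$. This proves the two upper bounds.

For the asymptotics, \eqref{near} allows us to restrict to $\lambda(\sigma)/K\leq r'\leq K\lambda(\sigma)$, with an error $O(z/K)+o(z)$. There $\Gamma$ is the set $|t'-\sigma|<r'$. By Proposition \ref{inertial}, $f_1$ is independent of time on this set up to $o(B\lambda^{-2})$. For a time-independent source, the terms on the right side of \eqref{Pformula} cancel for each $r'<r$. Finally $A=o(B)$, so the term with $\partial_t^2W_\lambda$ equals
\[
 -z(\sigma)\int_{1/K}^K\partial_y(y^3\Lambda_0\Lambda W)\,dy+o(z).
\]
Letting $K\to\infty$ finishes the proof.
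\end{proof}

\begin{lemma}\label{energy}
The local energy $\mathcal E(t)=\int_0^{\rho(t)/2}\big(\frac12u_t^2+\frac12u_r^2-\frac3{10}|u|^{10/3}\big)r^4dr$ satisfies
\[
 \mathcal E-E(W)=\big(\tfrac12\langle\Lambda W,\Lambda W\rangle+o(1)\big)\delta^2,\qquad \mathcal E'=-(\beta_0^2+o(1))\delta^3/\rho .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{emitted}, $r|g|+r^2|g_r|\lesssim z$ for $r\leq\rho/2$. We also have $|g|+r^2|\Box g|\lesssim z/r$ on all the backward rays concerned. So \eqref{incoming} gives $r^2|g_t|\lesssim z\log(\rho/r)$ for $r\leq\rho/2$. Consequently
\[
 \int_0^{\rho/2}(g_t^2+g_r^2+r^{-2}g^2)\,r^4dr\lesssim z^2\rho\lesssim\delta^3 .
\]
The kinetic part of $\mathcal E$ is therefore $\frac12\langle\Lambda W,\Lambda W\rangle\delta^2+O(\delta^{5/2})$. Expand the remaining part around $W_\lambda$. The zeroth order term is $E(W)+O(\delta^3)$. The linear term is the boundary value of $r^4g\,\partial_rW_\lambda$, which is $O(\delta^3)$. The higher order terms are $O(\delta^3)$, since $|W_\lambda|+|g|\lesssim r^{-3/2}$. This proves the first formula.

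Fix a time $t_1$ near $T$, and write $\delta_1=\delta(t_1)$, $\rho_1=\rho(t_1)$. Let $U$ be the wave \eqref{dipole} with $\beta(t)=(15\delta_1\rho(t))^{3/2}$. Then
\[
 \beta''=\beta_0\delta_1^{3/2}\rho^{-1/2},\qquad \cP U=-\beta''(t-r),\qquad r^3U=\beta(t)+\int_0^rr'\cP U\,dr' .
\]
Suppose $\rho(t)\simeq\rho_1$ and $r/\rho(t)$ stays in a compact subset of $(0,1)$. Then $r^3W_\lambda=(1+o(1))\beta(t)$ and $\cP W_\lambda=o(z)$. Lemma \ref{emitted} gives
\[
 |u-U|+r|u_r-U_r|=o(\delta_1^{3/2}\rho_1^{-3/2}).
\]
Apply \eqref{incoming} to $u$ and to $U$ along the ray through $(t_1,\rho_1/2)$. On this ray $|u|\lesssim\delta_{r'}^{3/2}r'^{-3/2}$. If $T=+\infty$, both $D(r^2u)$ and $D(r^2U)$ vanish where the ray leaves $\cK$. If $T<+\infty$, both are bounded at time $t_0$. By dominated convergence, $D(r^2u)-D(r^2U)=o(z)$ at $(t_1,\rho_1/2)$. Thus $\mathcal E'(t_1)$ equals the corresponding linear energy flux of $U$, up to $o(\delta_1^3/\rho_1)$.

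To compute this flux, evaluate $\beta$ at $t-r$ and check that
\[
 \tfrac12r^4(U_t^2+U_r^2)\,dr+r^4U_tU_r\,dt=-\beta''^2\,d(t-r)-d\Big(\frac{2\beta'^2}r+\frac{3\beta\beta'}{r^2}+\frac{3\beta^2}{2r^3}\Big).
\]
Along the line $r=\rho(t)/2$ the last bracket is constant by homogeneity, and $d(t-r)/\rho(t-r)=dt/\rho(t)$. The flux at time $t_1$ is therefore $-\beta_0^2\delta_1^3/\rho_1$.
\end{proof}

\paragraph{Proof of parts (b) and (c)} Put $X=2(\mathcal E-E(W))/\langle\Lambda W,\Lambda W\rangle$. By Lemma \ref{energy} and \eqref{constants},
\[
 X=(1+o(1))\delta^2,\qquad (X^{-1/2})'=\frac{1+o(1)}{\kappa\rho}.
\]
Integration gives $\delta=(\kappa+o(1))/|\log\rho|$. Since $\lambda=(1+o(1))\delta\rho$, we obtain \eqref{log1} or \eqref{log2} whenever $\omega B$ is unbounded. Proposition \ref{bounded} covers the remaining case. \qed

\section{Dynamics near the Ground State}

It remains to show that both logarithmic laws occur. The operator $L$ has one negative eigenvalue $-\gamma^2$, with a smooth, exponentially decaying radial eigenfunction $\mathcal Y$. Its radial kernel in $\dot H^1$ is spanned by $\Lambda W$; see \cite{dm}. A standard consequence (see \cite{j2}) is
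\begin{equation}\label{coercive}
 \|g\|_{\dot H^1}^2\lesssim\langle Lg,g\rangle+C\langle g,\mathcal Y\rangle^2\qquad\hbox{for radial $g$ with }\langle g,Z\rangle=0 .
\end{equation}
Fix $\mathcal Y_0\in C_0^\infty((0,\infty))$ with $\langle\mathcal Y_0,Z\rangle=0$ and $\langle\mathcal Y_0,\mathcal Y\rangle=1$. Fix a smooth function $\zeta$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$.

\begin{proposition}
For every small $b_0\neq0$ there is $a=O(b_0^2)$ such that the data
\[
 \big(\zeta(|b_0|r)W+a\mathcal Y_0,\ -b_0\zeta(|b_0|r)\Lambda W\big)
\]
give a regular bounded solution. This solution satisfies \eqref{log1} if $b_0<0$, and \eqref{log2} if $b_0>0$.
\end{proposition}
\begin{proof}
We impose the data at time $t_0=1/|b_0|$, so that $u=0$ for $r\geq t$.

\emph{Step 1: choice of $a$.} As long as $d=\|(g,u_t)\|_{\dot H^1\times L^2}$ is small, the orthogonality condition defines $\lambda$. We have $\lambda(t_0)=1$, $b(t_0)=b_0(1+O(a))$ and $|\lambda'|+|\lambda\lambda''|\lesssim d$. Put
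\[
 \xi_\pm=\lambda^{-2}\langle g,\mathcal Y_\lambda\rangle\pm\gamma^{-1}\lambda^{-1}\langle u_t,\mathcal Y_\lambda\rangle,\qquad \mathcal Y_\lambda=\lambda^{-3/2}\mathcal Y(r/\lambda).
\]
The equation, the conservation of energy and \eqref{coercive} give
\[
 \lambda\xi_\pm'=\pm\gamma\xi_\pm+O(d^2),\qquad d^2\lesssim b_0^2+a^2+\xi_+^2+\xi_-^2 .
\]
Initially $\xi_\pm=a+o(b_0^2)$. Let $C_2$ be large, and let $a$ range over the interval on which $|\xi_+(t_0)|\leq C_2b_0^2$. While $|\xi_+|\leq C_2b_0^2$, we have $|\xi_-|\lesssim C_2b_0^2$ and $d\lesssim|b_0|$. The last constant is independent of $C_2$ if $b_0$ is small. Thus $\xi_+$ can leave $[-C_2b_0^2,C_2b_0^2]$ only transversally. The values of $a$ leading to an upper exit, and those leading to a lower exit, form two disjoint, non-empty, relatively open sets. Some $a$ belongs to neither. For this value $d\lesssim|b_0|$ on all of $[t_0,T)$.

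By Theorem \ref{resolution}, this solution has one bubble, of scale $\lambda$. If $T<+\infty$, then $\lambda\to0$, and so $\lambda\lesssim|b_0|(T-t)$.

\emph{Step 2: a configuration starting at $t_0$.} We use the unweighted case if $b_0<0$ and the weighted case if $b_0>0$, with $\mu\equiv+\infty$. At time $t_0$ we have $r^{3/2}[g]\lesssim|b_0|$. The use of \eqref{incoming} in Lemma \ref{reduction}, now with $t_1=t_0$, gives (H2) with $\eps\simeq|b_0|$. Condition (H1) follows from Step 1. With $\zeta=\zeta(|b_0|r)$, the data of $h$ are
\[
 \big(a\mathcal Y_0+(\zeta-1)W,\ b_0(1-\zeta)\Lambda W+O(b_0^3)\Lambda W\big).
\]
By Lemma \ref{free},
\begin{equation}\label{haxis}
 |h(t_0+x,0)|\lesssim b_0^2\mathbf 1_{|x|\leq C}+|b_0|^3(1+|b_0x|)^{-4}.
\end{equation}
Hence (H3) holds with $H=Cb_0^2\,\omega(t_0)/\omega(t)$.

\emph{Step 3: persistence of the motion.} Let $\eta$ be a small absolute constant, and let $K$ be given by Proposition \ref{law}(b). Put $t_1=t_0+3K+C$. On $[t_0,t_1]$ we have $m\lesssim b_0^2$, by Proposition \ref{law}(a) and \eqref{slow}. So, as $b_0\to0$,
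\[
 \lambda(t_1)=1+o(1),\qquad b(t_1)=(1+o(1))b_0,\qquad B(t_1)\simeq H(t_1).
\]
For $t\geq t_1$, \eqref{haxis} and Lemma \ref{estimates}(a) give $[e]\lesssim|b_0|m(t)$ on the set $|t'-t|,r\leq K\lambda(t)$. Thus $|A|\lesssim\eta(B^*+H)$ on $[t_1,T)$. Whenever \eqref{half} holds we have $B^*+H\lesssim B$. The standing hypothesis of Lemma \ref{persistence} is therefore satisfied.

If $b_0<0$, part (a) of that lemma gives $T<+\infty$. By \eqref{ell}, $B\geq c\lambda^{-1.48}\to+\infty$. If $b_0>0$, then $\ell(t_1)=(1+o(1))t_1$ and part (b) applies. Then $\lambda$ increases, so $T=+\infty$, and $\omega B\to+\infty$. In both cases Section 5 gives the logarithmic law.
\end{proof}

\noindent These data converge to $(W,0)$ in $\dot H^1\times L^2$ as $b_0\to0$. This completes the proof of Theorem \ref{main}.

\end{document}
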